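\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\pr}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Infinitely many capillary minimal surfaces]{Infinitely many capillary minimal surfaces in generic three-manifolds}
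\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a capillary analogue of Yau's conjecture. For an open and dense set of metrics on any compact $3$-manifold with boundary, and for every angle $\theta\neq\frac\pi2$, there are infinitely many immersed minimal surfaces meeting the boundary at angle $\theta$. They are properly embedded when $\frac\pi4<\theta<\frac{3\pi}4$. No convexity of the boundary is assumed. For generic metrics the contact lines are dense in the boundary. The proof shows that every nondegenerate free boundary minimal surface can be doubled to a capillary surface, without any symmetry.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $(M^3,g)$ be a compact oriented Riemannian manifold with nonempty smooth boundary, and let $\bar n$ be the outer normal of $\pr M$. A \emph{$\theta$-capillary minimal surface} is a compact two-sided immersed surface $\Si$, meeting $\pr M$ exactly along $\pr\Si$, such that
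\[
H_\Si=0\ \text{ on }\Si,\qquad \langle\nu,\bar n\rangle=\cos\theta\ \text{ on }\pr\Si .
\]
If $\Si$ bounds a region $\Omega$, these are the Euler--Lagrange equations of Gauss' energy $|\Si|+\cos\theta\,|\pr\Omega\cap\pr M|$.

Li, Zhou and Zhu \cite{LZZ} developed a min-max theory for this energy. For an open and dense set of metrics it produces one almost properly embedded solution, possibly without boundary, for each angle and each constant mean curvature. De Masi and De Philippis \cite{DD} treated minimal surfaces in convex domains. In view of Yau's conjecture \cite{Yau}, one asks whether there are infinitely many solutions with a given angle. We prove that there are, again for an open and dense set of metrics.

\begin{theorem}\label{thm:main}
There is an open and dense set of smooth metrics on $M$ with the following property. For every $\theta\in(0,\pi)\setminus\{\frac\pi2\}$, $M$ contains infinitely many geometrically distinct, connected, $\theta$-capillary minimal surfaces with nonempty boundary. If $\frac\pi4<\theta<\frac{3\pi}4$, they can be chosen properly embedded.
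\end{theorem}

The set of metrics does not depend on $\theta$, and nothing is assumed about the curvature of $\pr M$. It consists of the metrics to which the next theorem applies.

\begin{theorem}\label{thm:doubling}
Let $S\subset(M,g)$ be a connected, properly embedded, nondegenerate free boundary minimal surface with $\pr S\neq\emptyset$, and let $\theta\neq\frac\pi2$. For every sufficiently small $\ep>0$ there is a connected $\theta$-capillary minimal surface $\Si_\ep$ such that:
\begin{enumerate}
\item as $\ep\to0$, $\Si_\ep\to2S$ as varifolds and $\pr\Si_\ep\to\pr S$ in Hausdorff distance;
\item along each component $\gamma$ of $\pr S$ there are $\lfloor|\gamma|/2\pi\ep\rfloor$ components of $\pr\Si_\ep$, each of diameter $O(\ep)$, and the genus of $\Si_\ep$ is $O(|\log\ep|)$;
\item $\Si_\ep$ is embedded outside a $C\ep$-neighbourhood of $\pr S$. If $\frac\pi4<\theta<\frac{3\pi}4$, it is properly embedded and bounds a region.
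\end{enumerate}
\end{theorem}

The surface $S$ may have any Morse index, including zero, and may be one-sided. We also obtain a density theorem in the spirit of Irie--Marques--Neves \cite{IMN}.

\begin{corollary}\label{cor:dense}
For a generic metric on $M$ in the sense of Baire, and every $\theta\neq\frac\pi2$, the union of the boundaries of the $\theta$-capillary minimal surfaces is dense in $\pr M$. For $\frac\pi4<\theta<\frac{3\pi}4$, the properly embedded ones suffice.
\end{corollary}

For closed manifolds, Yau's conjecture was settled by Marques--Neves \cite{MN}, Irie--Marques--Neves \cite{IMN} and Song \cite{Song}. The free boundary case $\theta=\frac\pi2$ is due to Guang--Li--Wang--Zhou \cite{GLWZ} and Z.~Wang \cite{W2}, building on \cite{LZ}. These proofs use the invariance of the energy under $\Omega\mapsto M\setminus\Omega$, which is lost when $\theta\neq\frac\pi2$. The same obstacle arises for prescribed constant mean curvature; see \cite{Dey,MZ}. Recent work on capillary hypersurfaces has greatly improved the regularity theory \cite{CEL,WZ}, but we know of no earlier result giving infinitely many solutions with a fixed angle $\theta\ne\frac\pi2$ in general containers.

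Our construction belongs to the doubling and desingularization methods of Kapouleas \cite{Kap,KM}. For $\theta=\frac\pi2$, Folha--Pacard--Zolotareva \cite{FPZ} doubled the equatorial disc of the ball with half-necks along its boundary, and Kapouleas--Li \cite{KL} used Scherk towers in the ball. Both constructions impose a large symmetry group. The closest work without symmetry is that of Chu--Stern \cite{CS}, who double closed minimal surfaces of index one in generic metrics. We take from them the idea of placing necks at an extremum of an interaction energy.

We do not treat nonzero mean curvature, or metrics with no surface $S$ as in Theorem \ref{thm:doubling}. Embeddedness for $\min\{\theta,\pi-\theta\}\le\frac\pi4$ also remains open: at the angle $\frac\pi4$, neighbouring contact curves of our model begin to touch.

\subsection{Overview of the proof}
Two sheets close to $S$ reach $\pr M$ at a right angle, so the contact angle is wrong by a fixed amount. We correct it with an explicit periodic boundary layer $\T$, in which two parallel sheets merge and attach to the wall along a row of closed curves. The layer is a L\'opez--Ros deformation \cite{LR} of half of a Scherk tower.

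The main difficulty is that the row has about $\ep^{-1}$ periods and no symmetry, so its linearized operator has many small eigenvalues. As in Montiel--Ros \cite{MR}, we read the second variation through the Gauss map. We find that each \emph{half-period} has exactly one unstable direction, even with free boundary conditions on its sides. We therefore let each half-period slide along the row independently. With these displacements fixed, the energy of the layer is uniformly convex modulo vertical translation. As a function of the displacements, it is uniformly concave in their differences. Both estimates are local, so they do not degenerate as the number of periods grows.

Away from the wall the gap between the sheets solves the Jacobi equation, and may change sign. We prevent this by inserting $O(|\log\ep|)$ catenoidal necks. Their positions solve an optimal location problem similar to that of \cite{BSV}. Finally we maximize the reduced energy over all displacements and positions. The maximum is interior, and it gives an exact solution.

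\subsection*{Outline of the paper}
Section \ref{S:prelim} describes the models and their second variation. Section \ref{S:necks} places the interior necks. Section \ref{S:setup} constructs the approximate solutions, and Section \ref{S:reduction} reduces the problem to finite dimensions. The main results are proved in Section \ref{S:proof}.

\section{Preliminaries}\label{S:prelim}

\subsubsection*{Basic notations}
Put $\alpha=\min\{\theta,\pi-\theta\}<\frac\pi2$ and $\La=|\log\ep|$. Constants $c,C>0$ depend only on $M,S,\alpha$, and all $o(1)$ terms are uniform as $\ep\to0$. The boundary curves of our surfaces bound small discs $D_i\subset\pr M$, and we use the energy
\[
\A(\Si)=|\Si|-\cos\alpha\sum_i|D_i| .
\]
Its critical points are $\theta$-capillary minimal surfaces for one of the two choices of normal. The second variation of $S$ is
\[
\J(v)=\int_S\big(|\nabla v|^2-Pv^2\big)-\int_{\pr S}\mathrm{II}(\nu_S,\nu_S)v^2,\qquad P=|A_S|^2+\operatorname{Ric}(\nu_S,\nu_S).
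\]
\emph{Nondegenerate} means that $\J$ has trivial kernel on $H^1(S)$. We write $d=\dist_S(\cdot,\pr S)$.

Identify a neighbourhood of $S$ with a neighbourhood of the zero section of its normal bundle. Do this so that $\pr M$ consists of the fibres over $\pr S$, and the fibre coordinate field $\partial$ is a unit normal along $S$. We write points as $(p,\ep t)$, so that the height $t$ is measured in units of $\ep$. Since $S$ is minimal, the area element of the graph of $u$ is
\begin{equation}\label{eq:L}
\mathcal L(p,u,\nabla u)=1+\tfrac12\,\mathfrak j(u)+O(|u|^3+|\nabla u|^3),\qquad \int_S\mathfrak j(u)=\J(u).
\end{equation}
Here $\mathfrak j(u)$ is $|\nabla u|^2$ plus terms of type $u\nabla u$ and $u^2$. We write as if $S$ were two-sided. All our models are symmetric under $t\mapsto-t$, so in the one-sided case the only change is that odd quantities are sections of the normal bundle.

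\subsection{The boundary layer}
Let $R=\cot(\alpha/2)>1$. For $|\zeta|\le R$, $\zeta\neq\pm i$, set
\begin{equation}\label{eq:model}
\begin{gathered}
x=\operatorname{Re}\Big(-2\arctan\zeta+(R^2+R^{-2})\arctan\frac{\zeta}{R^2}\Big),\\
y=\log\Big|\frac{\zeta^2+R^4}{R^2(\zeta^2+1)}\Big|,\qquad
t=(R^2-R^{-2})\operatorname{Im}\arctan\frac\zeta{R^2}.
\end{gathered}
\end{equation}
Let $h_0=(R^2-R^{-2})\operatorname{artanh}R^{-2}>0$.

\begin{lemma}\label{lem:model}
These formulas define an immersed minimal surface $\T\subset\{y\ge0\}$. It is invariant under translation by $2\pi e_x$ and under reflection in the planes $t=0$ and $x\in\pi\mathbb Z$. Moreover:
\begin{enumerate}
\item $\T$ meets $\{y=0\}$ only along $\pr\T$, which has one closed convex curve in each period. There $\nu_y=\cos\alpha$, and $\nu$ projects to an outward normal of the curve.
\item For large $y$, $\T$ consists of two graphs $t=\pm T(x,y)$, where $T-h_0$ and all its derivatives are $O(e^{-y})$.
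\item The Gauss map takes one period conformally and diffeomorphically onto $\{\nu_y\le\cos\alpha\}\setminus\{\pm e_t\}$.
\item If $\alpha>\frac\pi4$, then $\T$ is embedded.
\end{enumerate}
\end{lemma}

\begin{proof}
Formula \eqref{eq:model} is the Weierstrass representation with Gauss map $\zeta$ and with
\[
2\,\pr y=\frac{-2(R^4-1)\,\zeta\,d\zeta}{(\zeta^2+1)(\zeta^2+R^4)},\qquad
(\nu_x,\nu_y,\nu_t)=\frac{(2\operatorname{Re}\zeta,\ |\zeta|^2-1,\ 2\operatorname{Im}\zeta)}{1+|\zeta|^2}.
\]
The only zero of $\pr y$ is a simple one at $\zeta=0$, so the map is an immersion, and (3) holds. The functions $y,t$ are single valued. The function $x$ has period $\mp2\pi$ around $\pm i$, and no period around $|\zeta|=R$. The reflections are induced by $\zeta\mapsto\bar\zeta$ and $\zeta\mapsto-\bar\zeta$.

The function $y$ is the sum of the Green functions of the disc with poles $\pm i$. On $|\zeta|=R$ we have $\nu_y=\cos\alpha$, and the normal $\zeta/|\zeta|$ of the boundary curve turns once. It points outward because $t(iR)>0$. This gives (1). Near $\pm i$ we have $|\zeta\mp i|\asymp e^{-y}$, while $t$ is smooth with $t(\pm i)=\pm h_0$. This gives (2).

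For (4), let $U$ be the punctured upper half-disc. On $U$ we have $t>0$ and $\nu_t>0$. So the projection of $U$ to the cylinder $(\R/2\pi\mathbb Z)\times[0,\infty)$ is a local diffeomorphism, and it is one-to-one near the end.

On the real segment $x$ is odd, and $y$ decreases strictly with $|\zeta|$. The function $-x$ increases on $[0,1]$, decreases on $[1,R]$, is less than $\frac\pi2$, and ends at
\[
x_0:=-x(R)=\pi-\frac{2\alpha}{\sin^2\alpha}.
\]
The function $\pi\sin^2\alpha-2\alpha$ is strictly concave on $[\frac\pi4,\frac\pi2]$ and vanishes at both ends, so $x_0>0$. Hence the real segment projects to a simple arc. The semicircle projects monotonically onto the complementary interval of $\{y=0\}$, of length $2\pi-2x_0$. Thus $\pr U$ projects to a simple closed curve, and by counting degrees the projection is injective. So the upper half of $\T$ is a graph in $\{t>0\}$, and the lower half is its mirror image.
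\end{proof}

\subsection{Second variation on the models}
The imaginary $\zeta$-axis cuts $\T$ into half-periods $C_j$, $j\in\mathbb Z$, which we call \emph{cells}. Consecutive cells share an interface $I_j$ lying in a plane of symmetry. The function $\nu_x$ vanishes on the interfaces and has a sign on each cell.

Our second model is the catenoid $\K$ of waist one with vertical axis. Let $Q$ denote the second variation on either model, as a function of the normal speed $u$. On $\T$, the functions $\nu_x,\nu_t$ are Jacobi fields satisfying the Robin condition, which determines the Robin coefficient. So the Gauss map transforms $Q$ on a cell into
\begin{equation}\label{eq:cap}
\int_{D^+}\big(|\nabla u|^2-2u^2\big)-\cot(\pi-\alpha)\int_{\pr D\cap \overline{D^+}}u^2 .
\end{equation}
Here $D\subset S^2$ is the cap of radius $\pi-\alpha$ about $-e_y$, and $D^+$ is one of its halves. On $\K$ it gives $\int_{S^2}(|\nabla u|^2-2u^2)$.

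We fix the following data, compatible with the symmetries of the models. ``Even'' and ``odd'' always refer to $t\mapsto-t$.
\begin{itemize}
\item On each cell, a functional $\ell_j=\int\sigma_ju$, where $\sigma_j\ge0$ is smooth, even and compactly supported in the interior of $C_j$. On $\K$, three such functionals $\ell^0,\ell^1,\ell^2$, whose weights are a radial cutoff times $1,\nu_1,\nu_2$. The weights are chosen in Lemma \ref{lem:coercive}.
\item A \emph{core}, $\{y\le y_0\}$ in $\T$ or a compact piece of $\K$, containing these supports. Outside it the model is a pair of graphs.
\item A vector field $V$ with $\langle V,\nu\rangle>0$. It is tangent to the wall on $\pr\T$, and equals $\pm e_t$ on the upper and lower sheet outside the core. We put $Y=\nu_t/\langle V,\nu\rangle$, so $Y=\pm1$ there.
\item An even partition of unity $\chi_j$ on $\T$. We require that $\chi_j=1$ on $C_j$ except near its interfaces, that $\chi_j=1$ on $\operatorname{spt}\sigma_j$, and that $\chi_j$ depends only on $x$ for $y\geq y_0$.
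\end{itemize}

We write normal speeds as $u=\langle V,\nu\rangle w$, and regard $Q$ and the $\ell$'s as functions of $w$. Outside the core let $w_\pm$ be the values of $w$ on the two sheets, and put
\[
w_e=\tfrac12(w_++w_-),\qquad w_o=\tfrac12(w_+-w_-).
\]
Let $z_j(w)$ be the mean of $w_o$ over a fixed disc in $\{\chi_j=1,\ y_0<y<y_0+1\}$. On $\K$ let $z(w)$ be its mean over a fixed annulus.

Outside the core we integrate by parts to write the integrand of $Q$ as $\nu_t^2|\nabla w|^2$. This produces a term on the boundary of the core, and by symmetry no term on the interfaces. If $Z$ is a cell cut off at $y=L$, or $\K$ cut off at radius $L$, let $Q_Z$ be the corresponding part of $Q$. Put
\[
\|w\|_Z^2=\int_Z|\nabla w|^2+\int_{Z\cap\,\mathrm{core}}w^2 .
\]

\begin{lemma}\label{lem:coercive}
The weights can be chosen so that, for all large $L$ and with $c$ independent of $L$,
\[
Q_Z(w)\ge c\,\|w-z(w)Y\|_Z^2
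\]
whenever the functionals attached to $Z$ vanish on $w$. No condition is imposed on $\pr Z$. Also $\ell_j$ does not vanish on the normal speed $\nu_x$.
\end{lemma}

\begin{proof}
Separate variables on $D$, with polar radius $s\le\pi-\alpha$. In the first angular mode, $\sin s$ is a positive solution satisfying the Robin condition. So this mode is nonnegative, and the higher modes are positive. In the radial mode the regular solution $\cos s$ has exactly one zero. Its logarithmic derivative at the boundary is $\tan\alpha>0>\cot(\pi-\alpha)$. By Sturm's theorem this mode has one negative eigenvalue and no kernel.

The spectrum of \eqref{eq:cap} on $H^1(D^+)$ is that of the functions on $D$ symmetric in $\nu_x$. Thus it has one negative eigenvalue, with a positive even eigenfunction, and its kernel is spanned by $\nu_t$. Coercivity on the even functions orthogonal to the first eigenfunction persists if that eigenfunction is replaced by an $L^2$-close weight. This defines $\sigma_j$. On $S^2$ the nonpositive eigenfunctions are $1,\nu_1,\nu_2,\nu_t$, and we argue in the same way. Points have zero capacity, so this proves the inequality for $L=\infty$.

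Suppose it fails along a sequence $L_n\to\infty$, with $\|w_n\|_{Z_n}=1$ and $z(w_n)=0$. A weak limit has finite Dirichlet energy and $Q\le0$, so it vanishes. The terms of $Q_{Z_n}$ containing an undifferentiated $w_n$ live on the core, and hence tend to zero. The gradient terms are uniformly positive, a contradiction. The last claim holds because $\nu_x$ has a sign on $C_j$.
\end{proof}

Now close up $\T$ after $N$ periods. For $b=(b_j)_{j\in\mathbb Z/2N}$ set
\[
\phi_b=\sum_jb_j\chi_j,\qquad |b|_*^2=\sum_j(b_{j+1}-b_j)^2 .
\]
The displacement $\phi_be_x$ slides each cell along the row.

\begin{lemma}\label{lem:concave}
For every $b$ there is an even Lipschitz normal speed $u_b$, annihilated by all $\ell_j$, such that
\[
Q(\phi_b\nu_x+u_b)\le-c\,|b|_*^2 .
\]
On $C_j$ we have $|u_b|+|\nabla u_b|\le Ce^{-y}\max_\pm|b_{j\pm1}-b_j|$. The constants do not depend on $N$.
\end{lemma}

\begin{proof}
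Let $n_b=b_j\nu_x$ on $C_j$. This function is continuous, because $\nu_x=0$ on the interfaces. Integrating by parts on each cell gives $Q(n_b)=0$ and
\[
Q(n_b,u)=\sum_j(b_j-b_{j+1})\int_{I_j}u\,\pr_n\nu_x ,
\]
where $n$ is the conormal pointing from $C_j$ to $C_{j+1}$. By Lemma \ref{lem:model}(3), $\pr_n\nu_x\neq0$. Choose periodically even bump functions $\beta_j$, supported near $I_j$ and away from the weights, with $\int_{I_j}\beta_j\pr_n\nu_x=1$. Set
\[
u_b=n_b-\phi_b\nu_x+\tau\sum_j(b_{j+1}-b_j)\beta_j .
\]
It vanishes on the supports of the weights, and $Q(\phi_b\nu_x+u_b)\le(-2\tau+C\tau^2)|b|_*^2$. Fix $\tau$ small.
\end{proof}

\section{Placing the interior necks}\label{S:necks}

We need a positive function on $S$, equal to $h_0$ on $\pr S$, that solves the Jacobi equation away from the necks. Set
\[
H=4h_0,\qquad r_0=\ep^{1/4},\qquad s_0=\ep^{1/100},\qquad \kappa=\frac{2\pi}{\log(r_0/\ep)}=\frac{8\pi}{3\La}.
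\]
Let $\mu_p$ be the normalized length measure of $\pr B_{r_0}(p)\subset S$, and write $\av{\psi}_p=\int\psi\,d\mu_p$.

A catenoid of waist $\ep q$ has, at radius $r_0$ and in units of $\ep$, the height
\begin{equation}\label{eq:law}
a=q\log\frac{2r_0}{\ep q}
\end{equation}
up to $O(\ep)$. Its area inside this radius is $2\pi r_0^2+2\ep^2(\Phi_0(a)+O(\ep))$, where
\[
\Phi_0(a)=\pi q^2\Big(\log\frac{2r_0}{\ep q}-\frac12\Big),\qquad \Phi_0'(a)=2\pi q .
\]
For $a\in[\frac H4,4H]$ we take the solution $q\asymp\La^{-1}$ of \eqref{eq:law}. On this interval $\Phi_0-\frac\kappa2a^2$ is $o(\kappa)$ in $C^2$. Cutting off, we get a smooth even function $\Phi$, equal to $\Phi_0$ on $[\frac H2,2H]$, with
\[
\Phi(0)=0,\qquad \kappa_-\le\Phi''\le\kappa_+,\qquad \kappa_\pm=(1+o(1))\kappa .
\]

Fix a collar $\{d\le\delta_0\}$ on which $-\Delta-P$ satisfies the maximum principle. Let $\bar h$ be the Jacobi field there with values $h_0$ on $\pr S$ and $2H$ on $\{d=\delta_0\}$. Fix a small $\delta<\delta_0/3$ such that $\bar h<H/2$ on $\{d\le3\delta\}$.

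Call a finite set $X\subset\{d\ge\delta\}$ \emph{admissible} if its points are $s_0$-separated. Define
\begin{align*}
E(X)&=\inf\Big\{\tfrac12\J(h)+\sum_{p\in X}\av{\Phi(h)}_p:\ h=h_0\text{ on }\pr S\Big\}\in[-\infty,\infty),\\
\J_X(\psi)&=\J(\psi)+\kappa_-\sum_{p\in X}\av{\psi^2}_p,\qquad\psi\in H^1_0(S).
\end{align*}
Let $\lambda=\pi H^2/\La$. The function $E$ is upper semicontinuous, so $E(X)-\lambda|X|$ attains a maximum $m$ among admissible sets. Let $k\ge0$ be the cardinality of a maximizer, and put
\[
\G=\{X\text{ admissible}:\ |X|=k,\ E(X)-\lambda k\ge m-\La^{-2}\}.
\]

\begin{proposition}\label{prop:necks}
For small $\ep$ we have $k\le C\La$, and every $X\in\G$ has the following properties.
\begin{enumerate}
\item The points of $X$ lie in $\{d>2\delta\}$ and are $2s_0$-separated.
\item $\J_X(\psi)\ge c\|\psi\|_{H^1}^2$ on $H_0^1(S)$.
\item $E(X)$ has a unique minimizer $h_X$. Outside the discs $B_{r_0}(p)$, $p\in X$, it is a Jacobi field with $c\le h_X\le C$.
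\item Let $q_p$ correspond to $a_p=\av{h_X}_p$ by \eqref{eq:law}. Then $q_p\La=H+o(1)$. With $r=\dist(\cdot,p)$,
\[
h_X=q_p\log\frac{2r}{\ep q_p}+O(r_0/s_0)\qquad\text{for }r_0\le r\le4r_0 .
\]
The corresponding scaled estimates for derivatives hold when $r\ge2r_0$.
\item $h_X$ and $q_p$ depend smoothly on $X$, and $|\pr q_p/\pr p'|\le\La^C/r_0$.
\end{enumerate}
In particular $\G$ is compact, and $E=\max_\G E-\La^{-2}$ on its boundary.
\end{proposition}

\begin{proof}
\textbf{Step 1:} \textit{Rough bounds.}
Let $h^{(0)}\ge0$ be a fixed extension of the boundary value, supported in $\{d<\delta/2\}$. Using it as a competitor gives $E\le C$.

Next divide $\{d\ge\delta\}$ into about $A\La$ pieces of bounded shape and comparable size, and let $X$ consist of their centres. On the piece $Z$ with centre $p$,
\[
\int_Z\psi^2\le\frac{C}{A\La}\Big(\av{\psi^2}_p+\La\int_Z|\nabla\psi|^2\Big).
\]
On the collar, $\int_{d<\delta}\psi^2\le C\delta^2\int|\nabla\psi|^2$. As $\delta$ is small, a large fixed $A$ makes $\J_X$ uniformly coercive. Hence $m\ge-C$. It follows that $k\le C\La$, and that $E\ge-C$ on $\G$. From now on $X\in\G$.

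\medskip
\textbf{Step 2:} \textit{Coercivity.}
Let $\psi_1\geq 0$ be the $L^2$-normalized first eigenfunction of $\J_X$, with eigenvalue $\lambda_1$. Suppose that $\lambda_1\le\tau$, where $\tau$ is small. Then $\|\psi_1\|_{H^1}^2+\kappa\sum\av{\psi_1^2}_p\le C$. In particular $\psi_1\ge c$ on an interior set of measure at least $c$.

Testing the equation with $\chi^2/\psi_1$, for an interior cutoff $\chi$, gives
\[
\int\chi^2|\nabla\log\psi_1|^2\le C+C\kappa k\le C .
\]
So $\log\psi_1$ is locally bounded in $L^1$. The collar $\{d<3\delta/4\}$ meets none of the circles. By the Harnack and Hopf inequalities there, $\int_{\pr S}|\pr_n\psi_1|\ge c$. Thus, for $\tau$ small,
\[
\J(h^{(0)},\psi_1)=\lambda_1\int h^{(0)}\psi_1-h_0\int_{\pr S}|\pr_n\psi_1|\le-c .
\]
The competitors $h^{(0)}+s\psi_1$ now give $E(X)\le C-cs+\frac12(\tau+o(1))s^2$ for all $s>0$. For small $\tau$ this contradicts $E\ge-C$. Hence $\lambda_1\ge c$, which implies (2).

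The functional defining $E(X)$ is therefore uniformly convex. Its minimizer $h=h_X$ is bounded in $H^1$, and it is nonnegative because $\Phi$ is even. It solves
\begin{equation}\label{eq:h}
-\Delta h-Ph=-\sum_{p\in X}\Phi'(h)\mu_p\le0 ,
\end{equation}
so $h\le C$.

\medskip
\textbf{Step 3:} \textit{A sharp trace inequality.}
We claim that, for any point $p'$ with $d(p')\ge\delta$,
\begin{equation}\label{eq:trace}
\av{\psi^2}_{p'}\le\Big(\frac\La{8\pi}+C\Big)\J_X(\psi).
\end{equation}
Let $G\ge0$ solve $\J_X(G,\cdot)=\av{\cdot}_{p'}$. If $\J_X(u,\cdot)=\int f\,\cdot$, then $-\Delta|u|\le|f|+C|u|$, and so $\sup|u|\le C\|f\|_{L^2}$. By duality $\|G\|_{L^2}\le C$. Since $-\Delta G\le\mu_{p'}+CG$, we get
\[
\av G_{p'}\le\frac1{2\pi}\log\frac1{r_0}+C=\frac\La{8\pi}+C .
\]
The Cauchy--Schwarz inequality gives \eqref{eq:trace} with $\av\psi_{p'}^2$ on the left. To finish, use $\av{\psi^2}_{p'}-\av\psi_{p'}^2\le C\int|\nabla\psi|^2$ and (2).

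Since $\kappa\La/8\pi=\frac13$, it follows that $\J_{X\setminus p}\ge\frac12\J_X$ for $p\in X$. The same proof therefore gives \eqref{eq:trace} with $X\setminus p$ in place of $X$.

\medskip
\textbf{Step 4:} \textit{Adding a point.}
Suppose that $X\cup p'$ is admissible, with $p'\notin X$. By convexity and \eqref{eq:trace},
\begin{align*}
\lambda+\La^{-2}\ge E(X\cup p')-E(X)&\ge\inf_\psi\Big(\tfrac12\J_X(\psi)+\tfrac{\kappa_-}2\av{h+\psi}_{p'}^2\Big)\\
&\ge\frac{\av h_{p'}^2}{2(\kappa_-^{-1}+\La/8\pi+C)}=\frac{\pi+o(1)}{\La}\av h_{p'}^2 .
\end{align*}
As $h$ is a bounded subsolution, $h(p')\le H+o(1)$.

The components of $\bigcup_{p\in X}B_{s_0}(p)$ have diameter at most $2ks_0=o(1)$. So the maximum principle gives $h\le H+o(1)$ on all of $\{d\ge2\delta\}$. Comparing with $\bar h$ on the collar, we conclude that
\begin{equation}\label{eq:upper}
h\le H+o(1)\ \text{ on }S,\qquad h<H/2\ \text{ on }\{d\le3\delta\}.
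\end{equation}

\medskip
\textbf{Step 5:} \textit{Removing a point.}
Let $p\in X$. By convexity, \eqref{eq:h}, and \eqref{eq:trace} for $X\setminus p$,
\begin{align*}
\lambda-\La^{-2}\le E(X)-E(X\setminus p)&\le\av{\Phi(h)}_p+\sup_\psi\Big(\av{\Phi'(h)\psi}_p-\tfrac12\J_{X\setminus p}(\psi)\Big)\\
&\le\frac{16\pi+o(1)}{9\La}\av{h^2}_p .
\end{align*}
Hence $\av{h^2}_p\ge(\frac34H)^2-o(1)$.

On $B_{s_0/2}(p)$, the function $h$ is minus the Green potential of $\Phi'(h)\mu_p$, plus a function whose gradient near $p$ is $O(1/s_0)$. So its oscillation $O$ on $\pr B_{r_0}(p)$ satisfies $O\le C\kappa O+Cr_0/s_0$, and hence $O\le Cr_0/s_0$. Therefore $\frac34H-o(1)\le a_p\le H+o(1)$. In this range $\Phi'(a_p)=2\pi q_p$ and $a_p=(\frac34+o(1))q_p\La$. This gives the expansion in (4), and also $q_p\La\ge H-o(1)$.

Now apply Green's formula to \eqref{eq:h} on $B_{1/\La}(p)$, and average over $\pr B_{r_0}(p)$. For any other $p'\in X$ we obtain
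\[
a_p+\tfrac14q_p\La+q_{p'}\log_+\frac1{\dist(p,p')}\le\sup_{B_{1/\La}(p)}h+o(1),
\]
and the same holds without the third term. The first two terms add up to $q_p\La+o(1)\ge H-o(1)$. By \eqref{eq:upper}, it follows that $d(p)>2\delta$, that $q_p\La=H+o(1)$, and that $\log_+(1/\dist(p,p'))=o(\La)$. This proves (1) and (4).

Outside the discs, $(-\Delta+\sup|P|)h\ge0$, and $h\ge h_0$ on the boundary of that region. Comparison with the solution on $S$ having boundary value $h_0$ gives $h\ge c$. This proves (3).

For (5), pull back by diffeomorphisms that move $B_{r_0}(p')$ and are supported in $B_{2r_0}(p')$. The coefficients then change at rate $O(1/r_0)$, and we apply the implicit function theorem, using (2). Finally, by (1) no admissibility constraint is active on $\G$, which gives the last assertion.
\end{proof}

\section{Setups and approximate solutions}\label{S:setup}

\subsection{The surfaces}
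For each component $\gamma$ of $\pr S$ let $N_\gamma=\lfloor|\gamma|/2\pi\ep\rfloor$. Near $\gamma$ use Fermi coordinates of $S$, rescaled so that $x\in\R/2\pi N_\gamma\mathbb Z$ is proportional to arclength and $y=d/\ep$. In the coordinates $(x,y,t)$ the metric $\ep^{-2}g$ is Euclidean up to $O(\ep(1+y+|t|))$, and the wall is $\{y=0\}$.

Take one copy of $\T$ with $N_\gamma$ periods for each $\gamma$. Let $b=(b_j)$ list the displacements of all their cells. Our parameters are
\[
\omega=(X,b),\qquad X\in\G,\qquad |b|_*\le\eta:=\ep^{1/20}.
\]
Adding $2\pi$ to all the $b_j$ of one row has the same effect as shifting their index by two. We identify such parameters. The parameter set is then compact, and we may assume that $|b_j|\le C\ep^{-1/2}$.

Define a surface symmetric under $t\mapsto-t$ as follows.
\begin{itemize}
\item Near the wall, take $\T$ displaced by $\phi_be_x$. For $y\ge y_0$ this is a pair of graphs $t=\pm T_b$.
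\item For $y\geq y_0$, replace $T_b$ by $T_b+\chi(y)(h_X-h_0)$, where $\chi$ increases from $0$ to $1$ on $[y_0,y_0+1]$. Cut off $T_b-h_0$ on $\La^2\le y\le2\La^2$, and continue as $t=\pm h_X$.
\item Over $B_{2r_0}(p)$, $p\in X$, take the catenoid $t=\pm q_p\operatorname{arccosh}(r/\ep q_p)$ in normal coordinates. Interpolate to $\pm h_X$ on $2r_0\le r\le3r_0$.
\end{itemize}

The layer exerts a vertical force on $\pr S$, which we must balance. At $s\in\pr S$, regard the Lie derivative $\dot g=L_\partial g$ as a constant tensor on $\R^3$. Let $D_0$ be the planar disc bounded by one curve of $\pr\T$, and put
\[
f(s)=\frac1{8\pi}\Big(\int_{\text{one period of }\T}\tr_\T\dot g-\cos\alpha\,|D_0|\tr_{\pr M}\dot g\Big).
\]
The integral converges by Lemma \ref{lem:model}(2), since $\tr_S\dot g=0$. By nondegeneracy there is a unique smooth $v_0$, independent of $\ep$ and $\omega$, with
\begin{equation}\label{eq:v0}
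\J(v_0,\psi)+\int_{\pr S}f\psi=0\qquad\text{for all }\psi\in H^1(S).
\end{equation}

Transfer $V$, $Y$ and the functionals from the models to the symmetric surface. Given a function $w$ on that surface, displace it, in the above coordinates scaled by $\ep^{-1}$, by
\begin{equation}\label{eq:xi}
(w-zY)V+z\,e_t\ \text{ near the wall},\qquad wV\ \text{ elsewhere},\qquad z=\sum_jz_j(w)\chi_j .
\end{equation}
The two expressions agree outside the cores. Then apply the shear $t\mapsto t+v_0$. Call the result $\Si_\omega[w]$, and set
\[
\E_\omega(w)=\frac{\A(\Si_\omega[w])-2|S|}{2\ep^2},\qquad \mathcal R=D\E_\omega(0),\qquad B=D^2\E_\omega(0).
\]
On the model $\T$, the first field in \eqref{eq:xi} has the same normal component as $wV$. Its advantage is that adding a multiple of $Y$ to $w$ is an exact vertical translation.

\subsection{Norms}
Let $Z_j$ be the $j$-th cell cut off at $y=\ep^{-1/2}$. We call the union of these cells the \emph{strip}. Let $Z_p$ be the neck over $B_{r_0}(p)$, identified with part of $\K$, and let $z_p$ be the mean $z(w)$ on it. Let $S'\subset S$ be the complement of the strip and the discs $B_{r_0}(p)$. Define
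\[
\|w\|^2=\sum_j\|w-z_jY\|_{Z_j}^2+\sum_{p\in X}\|w-z_pY\|_{Z_p}^2+\|w_e\|^2_{H^1(S')}+\|w_o\|^2_{H^1(S')} .
\]
The trace, Poincar\'e and Hardy inequalities give
\begin{equation}\label{eq:hardy}
\ep\sum_jz_j^2+\sum_j(z_{j+1}-z_j)^2+\int_{y_0<y<\delta/\ep}\frac{w_e^2}{y^2}\,dx\,dy\le C\|w\|^2 .
\end{equation}

Let $\rho$ be a smooth function comparable to the smaller of $\ep+d$ and the distance to the axes of the necks. Then $\rho\ge c\ep/\La$, and the surface has bounded geometry in the metric $\rho^{-2}g$. We call its unit balls \emph{patches}. Means of an $H^1$ function in dimension two grow at most like the square root of the logarithm of the scale. Hence
\begin{equation}\label{eq:patch}
\text{the root mean square of $w$ on every patch is at most }C\La^{1/2}\|w\| .
\end{equation}

Put $[w]=\|w\|+|w|_{C^{2,1/2}}$, with H\"older norms taken in $\rho^{-2}g$. A first variation $\mathcal R'$ is given by an interior and a boundary density with respect to $\rho^{-2}g$. Let $[\mathcal R']_*$ be the sum of its norm dual to $\|\cdot\|$ and of the $C^{0,1/2}$ and $C^{1,1/2}$ norms of these densities.

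\begin{lemma}\label{lem:expansion}
There is a number $e_\ep$, independent of $\omega$, such that the following hold.
\begin{enumerate}
\item $\E_\omega(0)=e_\ep+E(X)+\frac14Q(\phi_b\nu_x)+O(\eta^3)$.
\item $\mathcal R(w)=\frac12Q\big(\phi_b\nu_x,\langle V,\nu\rangle w\big)+O(\eta^2)\|w\|$, where the first term is integrated over the strip. Also $[\mathcal R]_*\le C\eta$.
\item $B(w,w)=\frac12\sum_jQ_{Z_j}(w)+\frac12\sum_pQ_{Z_p}(w)+\int_{S'}\big(\mathfrak j(w_e)+\mathfrak j(w_o)\big)+O(\La^C\eta)\|w\|^2$.
\item If $[w_1],[w_2]\le\eta^{1/2}$, then
\[
\big[D\E_\omega(w_1)-D\E_\omega(w_2)-B(w_1-w_2,\cdot)\big]_*\le\La^C\big([w_1]+[w_2]\big)[w_1-w_2].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\La^Cr_0/s_0$ and $\La^C\ep^{1/4}$ are $O(\eta^4)$.

\medskip
\textbf{Step 1:} \textit{The form of the energy.}
Outside the cores the surface consists of two graphs $t=t_\pm$, and the energy is
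\begin{equation}\label{eq:graph}
\frac1{2\ep^2}\sum_\pm\int\big(\mathcal L(p,\ep t_\pm,\ep\nabla t_\pm)-1\big).
\end{equation}
On the core of a neck the integrand is a smooth function of the $1$-jet of $w/q_p$.

On the core of $C_j$, by \eqref{eq:xi}, the energy is an integral of a smooth function, with uniform bounds, of the following variables:
\begin{itemize}
\item the $1$-jet of $w-z_jY$;
\item the differences $z_{j\pm1}-z_j$ and $b_{j\pm1}-b_j$;
\item the location of the cell on $\pr S$, and the numbers $\ep$ and $\ep z_j$.
\end{itemize}
For $\ep=0$ it is the Euclidean energy. In particular, each derivative with respect to $z_j$ alone brings a factor $\ep$.

\medskip
\textbf{Step 2:} \textit{The mean curvature of $\Si_\omega[0]$.}
Away from the strip and the discs $B_{3r_0}(p)$, both $h_X$ and $v_0$ are Jacobi fields. So only the remainder in \eqref{eq:L} contributes to $\mathcal R$. Its density with respect to the area of $S$ is $O(\ep(1+\dist(\cdot,X)^{-2}))$.

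Over $B_{3r_0}(p)$ the catenoid is minimal for the Euclidean metric, and $S$ is minimal for $g$. The two metrics differ by $O(r+\ep)$. With Proposition \ref{prop:necks}(4) for the interpolation, the density of $\mathcal R$ on each patch is at most $\La^Cr_0/s_0$. There are $O(\La^2)$ such patches. By \eqref{eq:patch}, all the errors so far contribute $O(\eta^4)\|w\|$.

In the strip, use the coordinates $(x,y,t)$. Besides the bulk term above, the mean curvature and the error in the contact angle on $C_j$ are
\begin{equation}\label{eq:striperror}
O\Big(e^{-y/2}\big(\ep+\max_\pm|b_{j\pm1}-b_j|\big)\Big).
\end{equation}
The part independent of $\ep$ is the error of the displaced Euclidean model, and it is even. These bounds also hold for derivatives, which gives the H\"older part of (2).

\medskip
\textbf{Step 3:} \textit{Proof of (2).}
Let $\psi$ be an even function on the surface that equals $z$ for $y\le y_0$ and $w_o$ for $y\ge y_0+1$, interpolated in between. Cut it off outside $\{d<\delta\}$. On the strip, the $L^2$ norm of $e^{-y/4}(w-\psi Y)$ is at most $C\|w\|$. There are $O(\ep^{-1})$ cells. By \eqref{eq:striperror} and Taylor's formula in $b$, the Cauchy--Schwarz inequality gives the formula in (2) for $w-\psi Y$, with error $O(\ep^{1/2}+\eta^2)\|w\|$.

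It remains to estimate the first variation along the vertical field $\psi e_t$. It consists of terms containing $\nabla\psi$, and terms containing $\psi$ times a trace of $L_\partial g$. Expand the metric about $S$. The Euclidean terms cancel between the halves $t>0$ and $t<0$, for every $b$.

At the next order, the two sheets $v_0\pm h_X$ contribute $\J(v_0,\psi)$, by \eqref{eq:L}. The layer adds terms that decay like $e^{-y/2}$. Those containing $\nabla\psi$ have coefficients $O(\ep)$ in the coordinates $(x,y,t)$, so their sum is $O(\ep^{1/2})\|w\|$. In the others, we replace $\psi$ by $z_j$ on each period and $b$ by a constant, at the same cost by \eqref{eq:hardy}. The period at $s\in\pr S$ then contributes $2\pi\ep f(s)z_j$. The total is
\[
\J(v_0,\psi)+\int_{\pr S}f\psi+O(\ep^{1/2})\|w\|,
\]
where $\psi$ is extended across the cores by interpolating the $z_j$. By \eqref{eq:v0} this is $O(\ep^{1/2})\|w\|$. This proves (2).

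\medskip
\textbf{Step 4:} \textit{Proof of (1).}
The neck over $B_{r_0}(p)$ contributes $\Phi(a_p)$. By Proposition \ref{prop:necks}(4), this agrees with the contribution of the same disc to $E(X)$, up to $\La^Cr_0/s_0$. By \eqref{eq:graph}, the two sheets contribute the rest of $E(X)$, plus $\frac12\J(v_0)$, up to $O(\eta^4)$.

Expand the remaining energy of each cell in $\ep$. The terms of order zero add up to the Euclidean energy of the displaced model. Since $\T$ is critical, this is a constant plus $\frac14Q(\phi_b\nu_x)+O(\eta^3)$.

The terms of order $\ep$ are of two kinds. Consider first the term linear in $\chi(h_X-h_0)$. It vanishes when $b$ is constant, because $T$ solves the minimal surface equation and $\nabla T$ decays exponentially. The other terms do not involve $X$, and are smooth functions of the location of the cell and of $b_{j\pm1}-b_j$. The cell has moved a distance $O(\ep|b_j|)=O(\ep^{1/2})$. So all the terms of order $\ep$ differ from their values at $b=0$ by a total of
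\[
O\Big(\ep^{1/2}+\ep\sum_j|b_{j+1}-b_j|\Big)=O(\ep^{1/2}).
\]
The terms of order $\ep^2$ add up to $O(\ep)$. This proves (1).

\medskip
\textbf{Step 5:} \textit{Proof of (3) and (4).}
Differentiate the expressions of Step 1 twice. On the cells, the coefficients differ from those of $\frac12Q$ by $O(\eta)$. The terms containing $z_j$ alone are bounded by
\[
C\sum_j\big(\ep|z_j|\,\|w-z_jY\|_{Z_j}+\ep^2z_j^2\big)+C\ep^{1/2}\|w\|^2\le C\ep^{1/2}\|w\|^2 .
\]
On the necks the coefficients differ from those of $\frac12Q$ by $O(\La^Cr_0)$, and we use \eqref{eq:patch}. The lower order terms of \eqref{eq:graph} over the strip and the discs are $O(\La^C\ep^{1/4})\|w\|^2$, since these sets are thin. On $S'$ the coefficients differ from those of $\mathfrak j$ by $O(\ep/r_0)$. This proves (3).

Differentiate once more, and use $\ep/\rho\le C\La$ and \eqref{eq:hardy}. For $[w]\le\eta^{1/2}$ we get
\[
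|D^3\E_\omega(w)(w_1,w_2,w_3)|\le\La^C|w_1|_{C^1}\|w_2\|\,\|w_3\| .
\]
This gives the dual norm part of (4). On each patch, $D\E_\omega$ is a quasilinear elliptic operator with an oblique boundary condition, whose nonlinear terms have bounds $\La^C$. It also contains smoothing terms that come from $z$ and involve only neighbouring cells. This gives the H\"older part.
\end{proof}

\section{Reduction to finite dimensions}\label{S:reduction}

Let $\W$ be the space of $w$ annihilated by the functionals
\begin{equation}\label{eq:constraints}
\ell_j\ \text{ for every cell},\qquad \ell_p^1,\ \ell_p^2\ \text{ for every }p\in X .
\end{equation}
There is one constraint for each parameter in $\omega$.

Let $\mathc{N}$ be the span of the negative eigenfunctions of $\J$ on $H^1(S)$. Let $\W_+\subset\W$ be defined by the further conditions $\ell_p^0(w)=0$ for $p\in X$, and $\int_{S'}w_oe=0$ for $e\in\mathcal N$. Fix a compactly supported, even, rotationally symmetric function on $\K$ on which $Q<0$. Let $\W_-\subset\W$ be spanned by its copies on the necks and by the odd functions $eY$, $e\in\mathcal N$.

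\begin{lemma}\label{lem:split}
For small $\ep$ we have $B\ge c\|\cdot\|^2$ on $\W_+$ and $B\le-c\|\cdot\|^2$ on $\W_-$. Moreover $\W=\W_+\oplus\W_-$.
\end{lemma}

\begin{proof}
We may replace $B$ by the form $B_0$ displayed in Lemma \ref{lem:expansion}(3), for which even and odd functions are orthogonal. The claim on $\W_-$ follows from $B_0(eY)=\J(e)+o(1)\|e\|^2$. The codimension of $\W_+$ is at most $\dim\W_-$, so the splitting follows from the two inequalities.

By Lemma \ref{lem:coercive}, on $\W_+$ we have
\begin{equation}\label{eq:garding}
B_0(w)\ge c\|w\|^2-C\int_{S'}(w_e^2+w_o^2).
\end{equation}
Suppose that, along a sequence $\ep\to0$, there are $w\in\W_+$ with $\|w\|=1$ and $B_0(w)\le o(1)$. We may assume they are all odd or all even. By \eqref{eq:garding}, it suffices to show that $w\to0$ in $L^2(S')$.

\medskip
\textit{Case 1: $w$ is odd.}
Extend $w_o$ to a bounded sequence in $H^1(S)$, and let $v$ be a weak limit. The cell and neck terms of $B_0$ are nonnegative, and $|S\setminus S'|\to0$. Hence $\J(v)\le0$. Since $v\perp\mathcal N$ and $\J$ is nondegenerate, $v=0$.

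\medskip
\textit{Case 2: $w$ is even.}
We compare with $\J_X$. By \eqref{eq:hardy}, there is $L\in[\ep^{-1/4},\frac12\ep^{-1/2}]$ with
\[
\int_{L<y<2L}\big(|\nabla w_e|^2+y^{-2}w_e^2\big)\le C/\La .
\]
Define $\hat w\in H_0^1(S)$ by cutting off $w_e$ in this layer, setting it to zero for $y\le L$, and extending it harmonically into the discs $B_{r_0}(p)$. The cells truncated at $y=L$ contribute nonnegatively, by Lemma \ref{lem:coercive}. So the cell terms of $B_0$ are at least the Dirichlet energy of $\hat w$ in the strip, up to $o(1)$.

On a neck, the part within radius $\log\La$, in units of the waist, is nonnegative for the same reason. The square of the mean of $w_e$ on its boundary is at most $C(\log\log\La)\|w\|_{Z_p}^2$. On the remaining annulus the integrand is $(1+o(1))|\nabla w_e|^2$, and the logarithm of the ratio of the radii is $(1+o(1))2\pi/\kappa$. Expanding in Fourier series on this annulus, we get
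\[
\tfrac12Q_{Z_p}(w)\ge\int_{B_{r_0}(p)}|\nabla\hat w|^2+\kappa_-\av{\hat w^2}_p-o(1)\|w\|_{Z_p}^2 .
\]
Summing, we find $\J_X(\hat w)\le B_0(w)+o(1)$. By Proposition \ref{prop:necks}(2), $\hat w\to0$ in $H^1(S)$.
\end{proof}

\begin{proposition}\label{prop:reduction}
For small $\ep$ and every $\omega$, the restriction of $\E_\omega$ to $\W$ has a critical point $w_\omega$ with $[w_\omega]\le\La^C\eta$, depending smoothly on $\omega$. The function $F(\omega)=\E_\omega(w_\omega)$ satisfies
\begin{align}
F(X,0)&\ge e_\ep+E(X)-\La^C\eta^3,\label{eq:Flower}\\
F(X,b)&\le e_\ep+E(X)-c|b|_*^2+\La^C\eta^3 .\label{eq:Fupper}
\end{align}
\end{proposition}

\begin{proof}
For $w=w'+w''\in\W_+\oplus\W_-$, Lemma \ref{lem:split} gives
\[
B(w,w'-w'')\ge c(\|w'\|^2+\|w''\|^2).
\]
So $B$ is invertible on $\W$, uniformly in the norm $\|\cdot\|$.

Suppose $B(w,\cdot)=\mathcal R'$ on $\W$. Then $B(w,\cdot)-\mathcal R'$ is a combination of the functionals \eqref{eq:constraints}. Testing with bump functions on the cores bounds each coefficient by $\La^C[\mathcal R']_*$. By \eqref{eq:patch} and the Schauder estimates on each patch, $[w]\le\La^C[\mathcal R']_*$.

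The contraction mapping principle and Lemma \ref{lem:expansion}(2),(4) now produce $w_\omega$. It is locally unique, and smooth in $\omega$ by the implicit function theorem. Moreover
\[
F(\omega)=\E_\omega(0)+\max_{w''\in\W_-}\min_{w'\in\W_+}\Big(\mathcal R(w'+w'')+\tfrac12B(w'+w'',w'+w'')\Big)+O(\La^C\eta^3).
\]
When $b=0$, the dual norm of $\mathcal R$ is $O(\eta^2)$. Thus \eqref{eq:Flower} follows from Lemma \ref{lem:expansion}(1).

For \eqref{eq:Fupper}, take $w'=u_b/\langle V,\nu\rangle$ from Lemma \ref{lem:concave}, cut off in the strip at a negligible cost. It lies in $\W_+$, and $\|w'\|\le C\eta$. By parity and disjointness of supports, the main terms of $\mathcal R(w'')$ and $B(w',w'')$ vanish for $w''\in\W_-$. So both are $O(\La^C\eta^2)\|w''\|$, and maximizing over $w''$ adds only $O(\La^C\eta^4)$. By Lemma \ref{lem:expansion}(1)--(3),
\[
F(\omega)\le e_\ep+E(X)+\tfrac14Q(\phi_b\nu_x+u_b)+\La^C\eta^3 .
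\]
Lemma \ref{lem:concave} finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
\textbf{Step 1:} \textit{An interior maximum.}
Let $\omega$ maximize $F$ over the compact parameter set. By \eqref{eq:Flower},
\[
F(\omega)\ge e_\ep+\max_\G E-\La^C\eta^3 .
\]
At a boundary point of the parameter set, either $|b|_*=\eta$ or $E(X)=\max_\G E-\La^{-2}$. Both $\eta^2$ and $\La^{-2}$ are much larger than $\La^C\eta^3$. So \eqref{eq:Fupper} shows that $\omega$ is interior, and $dF(\omega)=0$.

\medskip
\textbf{Step 2:} \textit{The multipliers vanish.}
Let $\Si=\Si_\omega[w_\omega]$. Write $D\E_\omega(w_\omega)=\sum_im_i\ell_i$, where $\ell_i$ runs over the functionals \eqref{eq:constraints}. By elliptic regularity $\Si$ is smooth.

The map from a variation of $w$ to the resulting normal speed of $\Si$ is invertible. Indeed, it is multiplication by a positive function, plus terms that involve $z$. Those terms are supported in the cores, while $z$ is determined outside the cores.

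Consequently, for $\omega'$ near $\omega$, the fixed surface $\Si$ can be written as $\Si_{\omega'}[\tilde w_{\omega'}]$, with $\tilde w_\omega=w_\omega$. The energy $\E_{\omega'}(\tilde w_{\omega'})$ is constant, and $\ell_i(w_{\omega'})=0$. Differentiating both identities in $\omega'$ gives
\begin{equation}\label{eq:mult}
0=dF(\omega)=-\sum_im_i\,d\big(\ell_i(\tilde w_{\omega'})\big)\big|_{\omega'=\omega}.
\end{equation}

We claim that the square matrix in \eqref{eq:mult} is invertible. The number $\ell_j(\tilde w_{\omega'})$ depends only on $b_j'$. This is because $\chi_j=1$ both on $\operatorname{spt}\sigma_j$ and on the disc defining $z_j$, and because a change of $h_X$ is even and takes place outside the core. Changing $b_j'$ translates the model there. So the derivative is $-\int\sigma_j\nu_x+o(1)$, which is nonzero.

The numbers $\ell_p^1,\ell_p^2$ depend only on $X'$. Measure the motion of each point $p$ in units of its waist $\ep q_p$, and $\tilde w$ in units of $q_p$. Moving $p$ translates its neck, which gives a nonzero multiple of the $2\times2$ identity matrix. All other contributions come from $w_\omega$, from the variation of the coordinates, and from that of the waists. By Proposition \ref{prop:necks}(5), they are $O(\La^C\eta)$. Since $k\le C\La$, the claim follows.

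Hence all $m_i$ vanish, and $\Si$ is critical for $\A$. It is therefore a $\theta$-capillary minimal surface, and we call it $\Si_\ep$.

\medskip
\textbf{Step 3:} \textit{Geometry.}
The surface $\Si_\omega[0]$ is connected and two-sided. It has one boundary curve for each period, and its genus is $O(k)+O(1)$. Outside the cores and the discs $B_{r_0}(p)$, its two sheets are at distance at least $c\ep$, by Proposition \ref{prop:necks}(3). Over the discs it consists of catenoids.

The perturbation $w_\omega$ has size at most $\La^C\eta=o(1)$ relative to the local scale, even on the necks. Neighbouring cells are displaced relative to each other by at most $\eta$. Hence $\Si_\ep$ meets $\pr M$ only along its boundary, and it is embedded outside the cores of the rows. When $\alpha>\frac\pi4$ it is embedded there as well, by Lemma \ref{lem:model}(4), and it bounds the region between the sheets. The convergence statements are clear from the construction.
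\end{proof}

To find $S$ we use two known results on free boundary minimal surfaces. For a generic smooth metric on $M$ in the sense of Baire:
\begin{itemize}
\item every nonempty open subset of $\pr M$ meets a compact, properly embedded free boundary minimal surface (Z.~Wang \cite{W1});
\item every compact, properly embedded free boundary minimal surface is nondegenerate (Ambrozio--Carlotto--Sharp \cite{ACS}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:dense}]
Consider the metrics that admit a surface $S$ as in Theorem \ref{thm:doubling}. They form a dense set by the two results above, and an open set by the implicit function theorem. For such a metric and any $\theta\neq\frac\pi2$, the boundary curves of $\Si_\ep$ have diameter $O(\ep)$. So infinitely many of the $\Si_\ep$ are geometrically distinct. This proves Theorem \ref{thm:main}.

For a generic metric and a nonempty open set $U\subset\pr M$, choose $S$ with $\pr S\cap U\neq\emptyset$. By Theorem \ref{thm:doubling}(1), $\pr\Si_\ep$ meets $U$ for all small $\ep$. This proves Corollary \ref{cor:dense}.
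\end{proof}

\end{document}
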